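# A nearly tight treewidth bound for the Flat Wall Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $K_t$-minor-free graph of treewidth at least $t^2r\cdot\mathrm{polylog}(tr)$ has a flat wall of height $r$ after the deletion of $(1+o(1))t$ vertices. The compass of this wall can be chosen to have treewidth at most $t^2r\cdot\mathrm{polylog}(tr)$. Neither the exponent of $t$ nor that of $r$ in the threshold can be lowered. The proof also shows that treewidth $k^3\,\mathrm{polylog}\,k$ forces a $(k\times k)$-grid minor in every graph.

## 1 Introduction

The Flat Wall Theorem of Robertson and Seymour [24] says that a graph of large treewidth has either a large clique minor or a large wall that becomes essentially planar when a few vertices, the *apices*, are deleted. It underlies the irrelevant vertex technique. Algorithms using this technique discard vertices inside flat walls until the treewidth is small, so the treewidth threshold of the theorem governs their parameter dependence.

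### 1.1 The Flat Wall Theorem and its bounds

Sau, Stamoulis, and Thilikos proved the following variant, in which the compass of the wall also has bounded treewidth. The terminology is recalled in Section 2.

**Proposition 1** ([26, Theorem 8]). *There are functions $f(t)=2^{O(t^2\log t)}$ and $a(t)=O(t^{24})$ with the following property. If $r\ge3$ is odd and $G$ is $K_t$-minor-free with $\mathrm{tw}(G)>f(t)r$, then for some set $A$ of at most $a(t)$ vertices, $G\setminus A$ has a regular flatness pair of height $r$ whose compass has treewidth at most $f(t)r$.*

Their proof finds a large wall and then flattens a part of it by the theorem of Kawarabayashi, Thomas, and Wollan [16]. Better bounds are known for both steps.

- Chuzhoy [6] showed that a wall of height $O(t(t+r))$ suffices for flattening, with the optimal number $t-5$ of apices.
- Gorsky, Stamoulis, Thilikos, and Wiederrecht [12], building on [11], showed that treewidth $O(t^2k+t^{2304})$ forces $K_t$ or the $(k\times k)$-grid as a minor.
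- In general graphs, the exponent of the Grid Theorem was reduced from $98$ [3] to $9$ by Chuzhoy and Tan [8], and recently to $6$ by Hajiaghayi [13].

Disregarding the treewidth of the compass, these results give the thresholds $O(t^3r+t^{2304})$ and $\tilde O(t^6(t+r)^6)$. Cavallaro et al. [1] have remarked that newer bounds can be substituted into Proposition 1.

### 1.2 Our contribution

**(α) A nearly tight threshold.** Our main result is the following.

**Theorem 2.** *There is a constant $c$ with the following property. Let $t\ge5$, let $r\ge3$ be odd, and set*
$$f(t,r)=c\,t^2r\cdot\min\{\log^c(tr),\ t^2\log^ct\}.$$
*Every graph $G$ satisfies one of the following.*

1. *$K_t$ is a minor of $G$.*
2. *$\mathrm{tw}(G)\le f(t,r)$.*
3. *There are a set $A\subseteq V(G)$ with $|A|\le t+t/\log t$ and a regular flatness pair of $G\setminus A$ of height $r$ whose compass has treewidth at most $f(t,r)$.*

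**(β) A lower bound.** Treewidth $\Omega(t^2r)$ is necessary even when $\varepsilon r$ apices are allowed (Theorem 13). So the threshold of Theorem 2 is optimal up to a polylogarithmic factor whenever $r$ exceeds a constant multiple of $t$.

**(γ) A cubic Grid Theorem.** Treewidth $\tilde O(hr)$ forces an $r$-wall or all graphs of size $h$ as minors (Corollary 10). This lowers the exponent of the Grid Theorem from $6$ to $3$, the value proposed in [9]. The known lower bound is $\Omega(k^2\log k)$ [25].

**(δ) The method.** We do not look for one large wall. Instead we *draw* an expander with $\tilde O(t^2)$ vertices in $G$, allowing two edges to cross only inside a wall of height $\tilde O(r)$. If none of these walls has a flat part, their non-planarities combine into a clique minor. Both steps use one lemma: a graph in which all sets of polylogarithmic size expand contains every graph of size nearly its treewidth as a minor.

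Several ideas come from earlier work. Clustering by a potential function follows Chuzhoy [5] and Chekuri and Chuzhoy [3]. Splitting a highly connected graph at random in order to play the cut-matching game is due to Rao and Zhou [22]. Rerouting through clique minors, the analysis of jumps and crosses, and the descent to a smaller compass follow [24, 16, 6, 26]. Minors in small-set expanders were studied, in a different range, in [18].

**(ε) What remains open.** We do not remove the logarithmic factors or reach exactly $t-5$ apices. When $\log r$ exceeds a suitable power of $t$, the threshold $O(t^3r+t^{2304})$ above is smaller than ours. Also, Proposition 1 comes with a linear-time algorithm, whereas we prove existence only.

### 1.3 Organization of the paper

Section 2 gives the definitions and states our two technical results, Theorems 8 and 9. Section 3 establishes (α), (β), and (γ). The two technical results are proved in Section 4.

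## 2 Definitions and preliminary results

### 2.1 Preliminaries

**Conventions.** Logarithms have base two, and $O$ and $\Omega$ hide absolute constants. The letter $\lambda$ always denotes an integer exceeding a sufficiently large absolute constant.

**Graphs.** We write $\delta(U)$ for the set of edges with exactly one end in $U$. A *separation* of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A\cap B|$. A *model* of a minor is a family of disjoint connected *branch sets* with the required adjacencies. For a subgraph $F$, an *$F$-path* has both ends in $F$ and no other vertex or edge in $F$.

A set $X$ is *well-linked* if any two subsets $X_1,X_2$ of equal size are joined by $|X_1|$ disjoint paths. A graph of treewidth $k$ has a well-linked set of size $k$, and it has a balanced separator of size at most $k+1$ for every vertex weighting; see [14].

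We fix $\gamma>0$ and, for every large even $h$, a cubic graph $J_h$ on $h$ vertices with $|\delta(U)|\ge\gamma|U|$ whenever $|U|\le h/2$.

**Walls.** Let $r\ge3$ be odd. The *elementary $r$-wall* arises from the grid on $[2r]\times[r]$ by deleting the edges $\{(x,y),(x,y+1)\}$ with $x+y$ odd, and then the vertices of degree one. Its vertices of degree two are its *pegs*, and $(1,1),(2r-1,1),(2r,r),(2,r)$ are its *corners*. An *$r$-wall* $W$, or wall of *height* $r$, is a subdivision of this graph. It has $r$ horizontal paths, counting the top and bottom ones, and $r$ vertical paths.

We write $D(W)$ for the perimeter, and call the connected graph $W\setminus D(W)$ the *inside* of $W$. A *cross over $W$* is a pair of disjoint paths joining opposite corners.

A *box* of $W$ is a subwall formed by consecutive horizontal and vertical paths. It is *deep* if at least four further paths lie on each of its four sides. The pegs of a deep box are its vertices that have degree two in the box and degree three in $W$. We write $W^{(i)}$ for the box left after peeling off $i$ outer layers.

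**Lemma 3.** *Let $Z$ be a deep box of a wall $W$.*

1. *Any four pegs of $Z$ are joined to the corners of $W$ by disjoint paths of $W$ with no other vertex in $Z$. Such paths preserve the cyclic order.*
2. *If $P$ is a $W$-path from a vertex $x$ inside $Z$ to a vertex $y\notin Z$, then $W\cup P$ contains a cross over $W$.*

*Proof.* (1) There are four disjoint cycles surrounding $Z$. Each is met by four disjoint paths leaving the given pegs, and by four disjoint paths starting at the corners of $W$. Any three vertices miss a cycle and one path of each kind, so Menger's theorem applies. Planarity gives the order.

(2) As $W\setminus Z$ is connected, it has a path from $y$ to a corner of $W$. Sets that can be linked to the corners by disjoint paths form a matroid. Hence, by (1), $y$ and three corners of $Z$ can be so linked, using no other vertex of $Z$. Let $z$ be the corner of $Z$ whose path ends opposite to that of $y$. Join $x$ to $z$ through the inside of $Z$ and a side of $Z$ at $z$. Join the other two corners along the arc of $D(Z)$ avoiding $z$. ∎

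### 2.2 Renditions and flatness pairs

**Renditions.** Let $\Omega$ be a cyclically ordered set of vertices of a graph $K$. An *$\Omega$-rendition* draws some vertices of $K$, the *ground vertices*, in a closed disk, so that those on the boundary are exactly $\Omega$, in order. It also specifies *cells*: disks that meet only in ground vertices, each containing at most three ground vertices, all on its boundary.

Each cell is assigned a subgraph $F$, its *flap*. The ground vertices of $F$ are those of its cell, and they form the *base* $\partial F$. The flaps are edge-disjoint, have union $K$, and share only ground vertices.

By [26, Lemma 3] we may assume that renditions are *tight*. We use only three consequences:

- every edge between ground vertices is a flap by itself;
- any two vertices of $\partial F$ are joined by a path in $F$;
- a component of $F\setminus\partial F$ with a neighbor in $\partial F$ is adjacent to all of $\partial F$.

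**Proposition 4** ([23]; see also [16]). *$K$ has an $\Omega$-rendition if and only if it has no two disjoint paths whose ends lie in $\Omega$ and alternate in the cyclic order.*

**Flatness pairs.** A *flatness pair* $(W,\mathfrak R)$ of $G$ is a wall $W$ together with the following data $\mathfrak R$:

- a choice of pegs and corners;
- a separation $(X,Y)$ of $G$ with $V(W)\subseteq Y$, such that $X\cap Y$ lies on $D(W)$ and contains the pegs;
- a tight rendition of $G[Y]$ for the set $X\cap Y$, ordered along $D(W)$.

Its *compass* is $G[Y]$. By Proposition 4, the compass contains no cross over $W$.

A cycle $C$ of the compass is *normal* if it lies in no flap. A cell is then *$C$-perimetric* if its flap contains an edge of $C$, in which case its base has at least two vertices on $C$. Tracing $C$ through these cells gives a closed curve, and every ground vertex on this curve belongs to $C$. Every other cell is *$C$-internal* or *$C$-external*, according to its side of the curve. The *influence* of $C$ is the union of the flaps of the cells that are not $C$-external.

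*Regularity* is a normalization of flatness pairs introduced in [26]. We use it only through the following result.

**Proposition 5** ([26, Theorems 5 and 6]). *Let $(W,\mathfrak R)$ be a flatness pair of $G$ with compass $K$.*

1. *If $W'$ is a wall of $K$ with normal perimeter, then $G$ has a flatness pair of the height of $W'$ whose compass lies in the influence of $D(W')$.*
2. *$G$ has a regular flatness pair of the height of $W$ whose compass lies in $K$.*

**Lemma 6.** *Let $r\ge3$, and let $(W,\mathfrak R)$ be a flatness pair of $G$ of height $r+10$ with compass $K$. Then $G$ has a flatness pair of height $r$ whose compass lies in $K\setminus D(W)$.*

*Proof.* By Proposition 5, it suffices to show that the influence of $C=D(W^{(5)})$ avoids $D(W)$. Let $W^\circ$ be $W$ minus the inside of $W^{(4)}$. This graph is 2-connected, contains the pegs, and avoids $C$.

A flap containing an edge of $W^\circ$ has two base vertices in $W^\circ$, so its cell is not $C$-perimetric. Following $W^\circ$ from a peg, we see that all such cells are $C$-external, and that all ground vertices of $W^\circ$ lie outside the curve of $C$.

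Suppose that a flap $F$ of the influence contains $v\in D(W)$. Then its cell is $C$-perimetric, and $v$ is a base vertex and the only vertex of $W^\circ$ in $F$. By tightness, $F$ has a path from $v$ to $C$. An initial segment of it is a $W$-path from $v$ to the inside of $W^{(4)}$. Lemma 3 gives a cross over $W$ in $K$, a contradiction. ∎

### 2.3 Drawings

Let $R\ge3$ be odd. An *$R$-drawing* of a graph $J$ is a graph obtained as follows. Subdivide $J$, and choose some pairs of edges so that all their ends are distinct subdivision vertices. Replace each chosen pair $\{ac,bd\}$ by a new $R$-wall with corners $a,b,c,d$, in this cyclic order.

These walls are the *crossings* of the drawing, and the vertices of $J$ are its *original* vertices. A subdivision of a drawing is again a drawing, and drawings of subcubic graphs are subcubic.

**Observation 7.**

1. *Let $J$ be a subcubic minor of $K$. If an $R$-drawing of $K$ with $n$ crossings is a minor of $G$, then an $R$-drawing of $J$ with at most $n$ crossings is a subgraph of $G$.*
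2. *Let $K$ have $k$ vertices and $e$ edges. A grid of side $O((k+e)R)$ contains an $R$-drawing, with at most $ke$ crossings, of a graph $K'$ that has a model of $K$. The $i$-th branch set contains the $i$-th vertex of the first column.*

*Proof.* (1) Take a subdivision of $J$ in $K$. Where it uses only one edge of a chosen pair, route that edge through the wall. This gives a drawing of $J$ that is a subcubic minor of $G$, hence a topological minor.

(2) Represent the vertices by paths that start in the first column, fan out, and continue horizontally, $10R$ apart. Represent the edges by vertical segments, $10R$ apart. Place a wall wherever a segment passes over a path. ∎

Our two technical results are the following.

**Theorem 8.** *There is a constant $c_1$ with the following property. Let $J$ be a subcubic graph on $h\ge1$ vertices and let $R\ge3$ be odd. Every graph of treewidth at least $c_1hR\log^{c_1}(hR)$ contains, as a subgraph, an $R$-drawing of $J$ with at most $(hR)^{c_1}$ crossings.*

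**Theorem 9.** *There is a constant $c_2$ with the following property. Let $t\ge5$ and $\lambda\ge\max\{c_2,\log t\}$. Let $r\ge3$ and $R\ge r\lambda^{c_2}$ be odd, and set $h=2t^2\lambda^{c_2}$. Let $G$ be $K_t$-minor-free and let $L\subseteq V(G)$ have size at most $3t$. Suppose that $G\setminus L$ contains an $R$-drawing of $J_h$ with at most $2^{\lambda/2}$ crossings. Then, for some $A\subseteq V(G)$ with $|A|\le t+t/\log t$, the graph $G\setminus A$ has a flatness pair of height $r$ whose compass avoids $L$.*

## 3 Applications

### 3.1 Grids

**Corollary 10.** *There is a constant $c$ such that the following hold.*

1. *Every graph of treewidth at least $c\,hr\log^c(hr)$ contains an $r$-wall, or contains every graph with at most $h$ vertices and at most $h$ edges as a minor.*
2. *For $k\ge2$, every graph of treewidth at least $c\,k^3\log^ck$ has a $(k\times k)$-grid minor.*

*Proof.* A graph as in (1) is a minor of a subcubic graph $J$ with at most $3h$ vertices. Apply Theorem 8 with $R=r$. The drawing either has a crossing, which is an $r$-wall, or is a subdivision of $J$. For (2), take $h=2k^2$ and an odd $r\in\{k,k+1\}$. ∎

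### 3.2 Flat walls with compasses of bounded treewidth

**Proposition 11** ([12]). *A graph with no $K_m$ minor and no $(g\times g)$-grid minor has treewidth $O(m^2g+m^{2304})$.*

**Lemma 12.** *If $c$ is large enough, then the conclusion of Theorem 9 holds whenever $G$ is $K_t$-minor-free, $|L|\le3t$, and $\mathrm{tw}(G\setminus L)\ge N:=f(t,r)/4$.*

*Proof.* Take $\lambda=\lceil C\log(tr)\rceil$ for a large constant $C$. Take $h$ and the least $R$ allowed by Theorem 9. Then $(hR)^{c_1}\le2^{\lambda/2}$. So treewidth $t^2r\log^{O(1)}(tr)$ gives the required drawing, by Theorem 8.

This also gives the second bound in the minimum when $r\le t^{2304}$. For larger $r$, take $\lambda=\lceil C\log t\rceil$ instead. By Observation 7, a grid minor of side $O(hR)$ gives a drawing of $J_h$ with $O(h^2)\le2^{\lambda/2}$ crossings. By Proposition 11, treewidth $t^4r\log^{O(1)}t$ forces such a grid. ∎

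*Proof of Theorem 2.* Suppose that the first two outcomes fail. By Lemma 12, there are a set $A$ with $|A|\le t+t/\log t$ and a flatness pair of $G\setminus A$ of height $r$. Choose them so that the compass $K$ has as few vertices as possible.

Suppose that some flap $F$ has $\mathrm{tw}(F\setminus\partial F)\ge N$. Put $U=V(F)\setminus\partial F$ and $L=A\cup\partial F$. Then $|L|\le3t$, and $L$ contains all outside neighbors of $U$. Lemma 12, applied to $G[U\cup L]$, gives a set $A'$ and a flatness pair whose compass lies in $U$. This is also a flatness pair of $G\setminus A'$, contrary to the choice of $K$.

Now replace each flap with two base vertices by an edge, and each flap with three base vertices by a new vertex adjacent to the three. Of the other flaps keep only the bases. The resulting graph $K^*$ is planar. By tightness, $K$ contains a subdivision of $K^*$ with the ground vertices in their places.

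In a tree decomposition of $K^*$, replace every new vertex by its three neighbors, and attach decompositions of the flaps. This shows that
$$\mathrm{tw}(K)\le\max\{3\,\mathrm{tw}(K^*)+2,\ N+3\}.$$

Suppose that $\mathrm{tw}(K^*)\ge N$. Planar graphs of treewidth at least $6g$ have a $(g\times g)$-grid minor [25], and $N\ge12(r+10)$. So $K^*$ contains an $(r+10)$-wall. The corresponding wall of $K$ has more than three ground vertices on its perimeter, which is therefore normal. Proposition 5(1) and Lemma 6 give a flatness pair of height $r$ with a smaller compass, a contradiction.

Hence $\mathrm{tw}(K)\le4N=f(t,r)$. Proposition 5(2) makes the pair regular. ∎

### 3.3 A lower bound

We use the familiar device of replacing the vertices of an expander by grids.

**Theorem 13.** *There is $\varepsilon>0$ such that, for all sufficiently large $t$ and odd $r$, some $K_t$-minor-free graph $G$ has treewidth at least $\varepsilon t^2r$, while $G\setminus A$ has no flatness pair of height $r$ for any $A$ with $|A|\le\varepsilon r$.*

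*Proof.* Let $\ell=\lfloor r/200\rfloor$. Let $J$ be the Cartesian product of $J_h$ and $K_5$, a 7-regular expander. Replace each vertex $v$ by a $(7\ell\times7\ell)$-grid $\Gamma_v$. Divide its top row into seven intervals of length $\ell$, one for each edge at $v$. For each edge of $J$, join its two intervals by an order-preserving matching. Call the result $G$.

One handle accommodates each matching, so $G$ has Euler genus at most $35h$. The Euler genus of $K_t$ is at least $(t-3)(t-4)/6$. Hence $G$ is $K_t$-minor-free for some $h=\Omega(t^2)$.

Let $X$ be the union of the top rows, and consider a cut of $G$. Each top row is well-linked in its grid, so the number of its vertices on its minority side is at most the number of cut edges in that grid. Assigning each grid to its majority side and using the expansion of $J$ gives
$$|\delta(U)|=\Omega(\min\{|X\cap U|,|X\setminus U|\})\quad\text{for all }U.$$
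As $G$ has maximum degree four, $\mathrm{tw}(G)=\Omega(|X|)=\Omega(t^2r)$.

For a set $S$ of fewer than $\ell$ vertices, let $N_v(S)$ be the union of the rows and columns of $\Gamma_v$ that avoid $S$. These sets form a model of $J$, and each has diameter at most $21\ell$. All vertices outside $N(S)=\bigcup_vN_v(S)$ lie in fewer than $\ell$ columns. Sweeping these columns simultaneously, row by row, gives
$$\mathrm{tw}(G\setminus N(S))<2\ell.\tag{1}$$

Suppose that $|A|\le\ell-4$ and that $(W,\mathfrak R)$ is a flatness pair of $G\setminus A$ of height $r$. By (1), the central box of height $2\ell+1$ contains a vertex $x$ of some $N_v(A)$. By Lemma 3, for $j\ge4$, every $W$-path of the compass that starts in $W^{(j+1)}$ ends in $W^{(j)}$. So $x$ has distance at least $98\ell-5$ from $D(W)$ in $G\setminus A$.

The five sets $N_u(A)$, for $u$ in the copy of $K_5$ containing $v$, lie within distance $42\ell+1$ of $x$. They therefore form a model of $K_5$ in the compass. If each contained a ground vertex, we would obtain a $K_5$ minor in the planar graph on the ground vertices in which every base is a clique. So some $N_u(A)$ lies in $F\setminus\partial F$ for a flap $F$.

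The connected set $N(A\cup\partial F)$ meets $F\setminus\partial F$ and avoids its neighborhood, so it lies in $F\setminus\partial F$. But the horizontal and vertical paths of $W$ avoiding $\partial F$ form a connected graph that contains a peg, and hence avoids $F$. This graph has treewidth at least $r-3$, contrary to (1). ∎

## 4 Proofs of Theorems 8 and 9

### 4.1 Rooted minors

The first lemma is a form of the clique-linking lemma of Robertson and Seymour [24]. We include the standard proof.

**Lemma 14.** *Let $T\subseteq V(G)$ with $|T|\le k$, and let $G$ have a model of $K_m$, where $m\ge2k\ge2$. There is a separation $(A,B)$ of order at most $k$ such that $T\subseteq A$, some branch set lies in $B\setminus A$, and $G[B]$ has a model of $K_{m-k}$ in which the vertices of $A\cap B$ lie in distinct branch sets.*

*Proof.* Call disjoint non-empty sets $G_1,\dots,G_m$ a *$T$-model* if each is connected or has all its components meeting $T$, and any two are adjacent or both meet $T$. Call $(A,B)$ *relevant* if $T\subseteq A$ and some $G_i\subseteq B\setminus A$. In that case the sets $G_i\cap B$ form an $(A\cap B)$-model in $G[B]$, whose relevant separations extend to relevant separations of $G$ of the same order.

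By taking a relevant separation of minimum order, it suffices to prove the following: if none has order less than $|T|$, then there is a model of $K_{m-|T|}$ with the vertices of $T$ in distinct branch sets.

We use induction on the size of $G$, and may delete the edges inside $T$. If some relevant separation of order $|T|$ has $A\cap B\ne T$, apply induction to $G[B]$ and link $T$ to $A\cap B$ by Menger's theorem. Otherwise, contracting an edge that does not join two different sets $G_i$ preserves the hypotheses. So we may assume that there is no such edge.

The sets $G_i$ avoiding $T$ are now single vertices. They form a clique of size at least $m-|T|$ containing all neighbors of $T$. A violation of Hall's condition would give a relevant separation of order less than $|T|$. So $T$ can be matched into this clique. ∎

**Lemma 15.** *Let $|T|\le k\le g$ with $k\ge1$, and let $G$ have a grid minor of side $20k^2g$. There are a separation $(A,B)$ of order at most $k$ with $T\subseteq A$, and a model of the $(g\times g)$-grid in $G[B]$, such that the first $|A\cap B|$ branch sets of its first column each contain a vertex of $A\cap B$.*

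*Proof.* Marx, Seymour, and Wollan [19, 2.1] prove that a model rooted in this way at a set $S$, with $|S|\le k$, exists under the following condition. There is a grid model of side at least $(k+1)(g+2k)$, and no separation of order less than $|S|$ has $S$ in its first side and a whole row in its second.

Choose $(A,B)$ of minimum order with $T\subseteq A$ and a row in $B$. All rows and columns avoiding $A\cap B$ lie in $B\setminus A$. So $B\setminus A$ contains a subgrid of side $(k+1)(g+2k)$.

Suppose that a separation $(A',B')$ of $G[B]$ violates the condition for this subgrid and $S=A\cap B$. Then $(A\cup A',B')$ is a separation of $G$ of smaller order. Its second side contains a whole column of the original grid that avoids the separator, and hence a whole row. This contradicts the choice of $(A,B)$. ∎

### 4.2 The main lemma

We need five known results.

**Proposition 16.**

1. (Confluent flows [4].) *Suppose that vertex demands in a digraph can be routed fractionally to $n$ sinks with at most $\theta$ units through every vertex, sinks included. Then they can be routed with at most $\theta(1+\ln n)$ units through every vertex, using at most one outgoing arc at each vertex.*
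2. (Karger and Stein [15].) *If a weighted $n$-vertex graph has minimum cut $\kappa>0$, then for every positive integer $i$ it has at most $n^{2i}$ cuts of weight at most $i\kappa$.*
3. (Win [27].) *If $G$ is connected, $k\ge3$, and $G\setminus S$ has at most $(k-2)|S|+2$ components for every $S$, then $G$ has a spanning tree of maximum degree at most $k$.*
4. (Cut-matching game [17].) *For even $k$, one can choose $O(\log^2k)$ bisections of a $k$-set adaptively so that, whichever perfect matching across each bisection is supplied, the union of the matchings has edge expansion $\Omega(1)$.*
5. (Chuzhoy and Nimavat [7].) *For some constant $c$, a $k$-vertex graph with edge expansion $\alpha<1$ and maximum degree at most $d$ contains as a minor every graph with at most $\frac{k}{c\log k}(\alpha/d)^c$ vertices and edges.*

In a graph with positive edge weights $w$, degrees are weighted. We write $\mathrm{vol}(S)$ for the sum of the degrees in $S$, $w(S,S')$ for the weight between two disjoint sets, and $\bar S$ for the complement of $S$.

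**Lemma 17.** *There is a constant $c_0$ with the following property. Let $H=(V,E)$ be a connected weighted graph, and let $\pi:V\to\mathbb R_{\ge0}$. Suppose that, for all $v\in V$ and $S\subseteq V$,*

- (H1) $2^{-\lambda}\mathrm{vol}(V)\le\deg(v)\le1$ *and* $\pi(v)\le\deg(v)$;
- (H2) $w(\delta(S))\ge\lambda^{-1}\min\{\mathrm{vol}(S),\mathrm{vol}(\bar S),\lambda^{35}\}$;
- (H3) $w(\delta(S))\ge\min\{\pi(S),\pi(\bar S)\}$.

*Then every graph with at most $\pi(V)/\lambda^{c_0}$ vertices and edges is a minor of $H$.*

*Proof.* We may assume that $\mathrm{vol}(V)\ge\pi(V)\ge\lambda^{60}$. Note that $|V|\le2^\lambda$. Set
$$\phi=\lambda^{-3},\qquad q=\lambda^{13},\qquad s=\lambda^{18}.$$
A *block* is a model of $K_q$ whose branch sets have volume in $[s,s+1]$. Call a set $C$ *expanding* if $w(S,C\setminus S)\ge\phi\min\{\mathrm{vol}(S),\mathrm{vol}(C\setminus S)\}$ for all $S\subseteq C$. Volumes always refer to $H$.

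**Step 1. Every expanding set $C$ of volume at least $\lambda^{35}$ contains a block.**

We follow the greedy method of Plotkin, Rao, and Smith [21]. Maintain a partition $C=Z\cup M\cup U$, starting with $U=C$. The set $M$ consists of fewer than $q$ pairwise adjacent branch sets of the required volume, and
$$w(Z,U)\le\tfrac\phi2\mathrm{vol}(Z),\qquad \mathrm{vol}(Z)\le\tfrac18\mathrm{vol}(C).$$

If possible, move to $Z$ either a branch set with no neighbor in $U$, or a non-empty set $S\subseteq U$ with $\mathrm{vol}(S)\le\mathrm{vol}(U)/2$ and $w(S,U\setminus S)\le\frac\phi2\mathrm{vol}(S)$. The first inequality is preserved. After the move, $\mathrm{vol}(Z)\le\frac58\mathrm{vol}(C)$, so
$$\tfrac35\phi\,\mathrm{vol}(Z)\le w(Z,C\setminus Z)\le\tfrac\phi2\mathrm{vol}(Z)+q(s+1).$$
Thus $\mathrm{vol}(Z)\le20\lambda^{34}$, and the second inequality is preserved too.

If no move is possible, balls in $H[U]$ grow in volume by a factor of at least $1+\phi/2$ per step until they cover more than half of $U$. By (H1), $H[U]$ has diameter at most $4\lambda^4$. So some connected subset of $U$ with at most $q(4\lambda^4+1)\le s$ vertices is adjacent to every branch set. Enlarge it to volume in $[s,s+1]$ and add it to $M$.

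Each step enlarges $Z$ or adds a branch set, so eventually there are $q$ branch sets.

**Step 2. Covering $H$ by enlarged blocks.**

Take a maximal family of disjoint blocks, and let $U$ be the set of uncovered vertices. Given $S\subseteq U$, split it recursively along violating cuts until all pieces are expanding. A vertex is on the smaller side at most $\lambda$ times, so the edges cut have total weight at most $\phi\lambda\,\mathrm{vol}(S)$. By Step 1, every piece has volume less than $\lambda^{35}$. Summing (H2) over the pieces gives
$$w(\delta(S))\ge(\lambda^{-1}-2\phi\lambda)\,\mathrm{vol}(S)\ge\mathrm{vol}(S)/(2\lambda).$$

By the max-flow min-cut theorem, all $u\in U$ can simultaneously send $\deg(u)$ units to the blocks, with at most $2\lambda w(e)$ units on each edge $e$. Divide each branch set arbitrarily into at most $s+2$ sets of volume at most $2$, and regard each of these as one sink. At most $4\lambda$ units pass through any vertex or sink.

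Proposition 16(1) now partitions $U$ into trees attached to the branch sets. Add these trees to the branch sets. Each branch set remains connected and has volume at most
$$s+1+4\lambda(1+\lambda)(s+2)\le\lambda^{21}.$$

From now on, "block" refers to the enlarged blocks. They partition $V$, and each has volume between $\lambda^{31}$ and $\lambda^{34}$. Let $M$ be the weighted graph obtained by contracting every block. By (H2), its minimum cut $\kappa$ is at least $\lambda^{30}$.

**Step 3. Disjoint copies of $M$.**

Color the branch sets independently and uniformly with colors $0,\dots,\lambda^3-1$. Let $M_i$ be the spanning subgraph of $M$ given by the edges of $H$ with both ends of color $i$, and let $w_i$ be its weight function.

Fix a color $i$ and a cut of $M$ of weight $x$. Expose the colors on one side first, and then those on the other side. Each branch set contributes at most $\lambda^{21}$ to the cut. Two applications of Chernoff's bound show that the cut retains weight at least $x/(4\lambda^6)$ in $M_i$, except with probability at most
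$$2\exp\big(-x/(16\lambda^{27})\big)\le2\exp(-\lambda^2x/\kappa).$$
By Proposition 16(2), the total failure probability is at most $\lambda^3\sum_{j\ge1}2^{2(j+1)\lambda+1}e^{-j\lambda^2}<1$. So we may fix a coloring with
$$w_i(\delta(S))\ge w(\delta(S))/(4\lambda^6)\quad\text{for all }i\text{ and all }S\subseteq V(M).\tag{2}$$

In particular, every block $B$ receives every color. The union $B^i$ of its branch sets of color $i$ is connected, and for $i\neq0$ it is adjacent to $B^0$.

**Step 4. Building an expander.**

For non-empty $S$, every component of $M_0\setminus S$ sends weight at least $\lambda^{24}/4$ to $S$. So there are at most $4\lambda^{10}|S|$ components. By Proposition 16(3), $M_0$ has a spanning tree of maximum degree at most $\lambda^{11}$. Repeatedly cut off a lowest subtree of $\pi$-weight at least $5\lambda^{40}$. This gives disjoint connected sets $X_1,\dots,X_k$ of $M_0$, each of at least this weight, where $k\ge\pi(V)/\lambda^{52}$ is even.

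We claim that, for every color $i\ne0$ and every bisection of $[k]$, there are $k/2$ disjoint paths in $M_i$ that match the sets $X_j$ across the bisection. Otherwise, add for each $j$ a new vertex adjacent to all of $X_j$ and apply Menger's theorem. We obtain a set $Y$ of $y$ blocks that separates at least $y+1$ of the sets $X_j$ on one side from at least $y+1$ on the other. Let $S$ be the union of the components of $M_i\setminus Y$ that meet the former sets. By (H3) and (2),
$$y\lambda^{34}\ge w_i(\delta(S))\ge\frac{5(y+1)\lambda^{40}-y\lambda^{34}}{4\lambda^6},$$
which is false. This proves the claim.

Play the cut-matching game on $[k]$, using a new non-zero color in each of its $O(\lambda^2)$ rounds. Represent $j$ by the connected set $\bigcup_{B\in X_j}B^0$, and a path of $M_i$ by the union of the sets $B^i$ along it. This shows that $H$ has a $k$-vertex minor with maximum degree at most $\lambda^3$ and, after removing parallel edges, edge expansion at least $\lambda^{-4}$. Proposition 16(5) completes the proof. ∎

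### 4.3 Proof of Theorem 8

Let $\lambda=\lceil C\log(hR)\rceil$, and set
$$p=16\lambda^{35},\qquad \Delta=R\lambda^{c'},\qquad D=p\Delta,\qquad x=100h\Delta\lambda^{c_0}.$$
Here $c'$ is a large constant, and $C$ is large in terms of $c'$ and $c_0$.

Chekuri and Chuzhoy [2] showed that a graph of treewidth at least $k$ has a subcubic topological minor with $k^{O(1)}$ vertices and treewidth $\Omega(k/\log^{O(1)}k)$. Hence, if $c_1$ is large, the given graph has a subcubic minor $G_0$ with $x^{O(1)}$ vertices and a well-linked set $X$ of size $x$. By the choice of $C$, both $D$ and $|V(G_0)|$ are at most $2^{\lambda/10}$.

Choose $G_0$ minimal under taking subgraphs in which $X$ is well-linked. In particular, $G_0$ is connected. Call a set $U$ *small* if $|U\cap X|\le x/2$. Small sets satisfy $|U\cap X|\le|\delta(U)|$.

**Step 1. If $U$ is small and $|\delta(U)|\le j$, where $j\ge1$, then $G_0[U]$ has no grid minor of side $320j^3$.**

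Otherwise, let $T$ consist of $U\cap X$ and the ends in $U$ of the edges of $\delta(U)$. Apply Lemma 15 to $G_0[U]$, with $k=2j$ and $g=2j+2$, to obtain $(A,B)$ and a rooted grid.

Consider disjoint paths joining two subsets of $X$. For each path that meets $B$, its first and last vertices in $B$ lie in $A\cap B$. We reconnect the set of first vertices to the set of last vertices inside the rooted grid. Common vertices stay fixed. The others are paired by a non-crossing matching, which is routed by nested paths in the first $j+1$ columns.

The last column is never needed. So $X$ stays well-linked after the deletion of an edge of that column, a contradiction.

**Step 2. Clusters.**

Let $\varphi(z)=z\log(2z)$. Among all partitions of $V(G_0)$ into small sets $K$ with $|\delta(K)|\le D$, choose one that minimizes $\sum_K\varphi(|\delta(K)|)$. Its parts are the *clusters*. For a vertex set $U$, let $b(U)$ be the number of ends in $U$ of edges joining different clusters.

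If $U$ is a small union of clusters and $|\delta(U)|\le D$, then merging these clusters does not decrease the sum. Hence
$$b(U)\le|\delta(U)|\log(2D).\tag{3}$$

If a cluster is partitioned into $K_1$ and $K_2$, with $e$ edges between them, then
$$\min\{b(K_1),b(K_2)\}\le\lambda e.\tag{4}$$
To see this, write $b_i=b(K_i)$ and assume that $e<b_1\le b_2$. Splitting the cluster is then allowed, so
$$b_1\le\varphi(b_1+b_2)-\varphi(b_1)-\varphi(b_2)\le\sum_{i=1}^2\big(\varphi(b_i+e)-\varphi(b_i)\big)\le2e(\log(2D)+2).$$
In particular, clusters are connected.

Using a spanning tree, partition each cluster $K$ with $b(K)\ge\Delta$ into connected sets $P$ with $\Delta\le b(P)\le4\Delta$. Call these sets *ports*. Every other cluster is a single port. A cluster has at most $p$ ports.

**Step 3. The auxiliary graph.**

Let $H$ have the ports as its vertices. Keep each edge of $G_0$ between different clusters, with weight $1/(8\Delta)$. Join any two ports $P,P'$ of the same cluster $K$ by a *virtual* edge of weight $b(P)b(P')/(8\Delta\,b(K))$. For a port $P\subseteq K$, set
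$$\pi(P)=\frac{|X\cap K|\,b(P)}{32\Delta\,b(K)}.$$
The degree of $P$ lies between $b(P)/(8\Delta)$ and $b(P)/(4\Delta)$, and $|X\cap K|\le b(K)$. So (H1) holds.

Let $S$ be a set of ports, identified with its union, and put $\omega=8\Delta\,w(\delta(S))$. Round $S$ to a union $S^*$ of clusters by assigning each cluster to the side with the larger value of $b$. Replacing both sets by their complements if necessary, assume that $S^*$ is small.

Let $\mu=b(S\triangle S^*)$. The virtual edges contribute at least $\mu/2$ to $\omega$. Hence $\mu\le2\omega$ and $|\delta_{G_0}(S^*)|\le2\omega$. It follows that
$$32\Delta\,\pi(S)\le|X\cap S^*|+\mu\le4\omega,$$
which gives (H3).

If $w(\delta(S))\le\lambda^{35}$, then $2\omega\le D$. By (3), $b(S)\le2\omega(\log(2D)+1)$. So $\mathrm{vol}(S)\le\lambda\,w(\delta(S))$, which gives (H2).

Since $\pi(V(H))=x/(32\Delta)$, Lemma 17 shows that $J$ is a minor of $H$. As $J$ is subcubic, $H$ contains a subdivision $J'$ of $J$.

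**Step 4. Realizing the virtual edges.**

Let $K$ be a cluster with at least two ports. Let $T\subseteq K$ consist of the ends of the non-virtual edges of $J'$, together with one vertex from every port. Then $|T|\le k:=4p$.

By (4) and the existence of balanced separators, $\mathrm{tw}(G_0[K])=\Omega(\Delta/\lambda)$. Put $g_0=320(4k\lambda)^3$. Let $g=O(g_0+k^2R)$ be at least $g_0$ and large enough to apply Observation 7(2) to $K_k$. If $c'$ is large, Proposition 11 gives in $G_0[K]$ a clique minor of order $g_0^2+2k$ or a grid minor of side $20k^2g$.

Apply Lemma 14 or Lemma 15 accordingly. We obtain a separation $(A,B)$ of $G_0[K]$ of order at most $k$, with $T\subseteq A$, and a clique or grid model in $B$ rooted at $A\cap B$. In both cases $G_0[B]$ has a grid minor of side $g_0$.

We claim that every port of $K$ meets $B$. Otherwise $b(A\setminus B)\ge\Delta>3k\lambda$. At most $3k$ edges join $A\setminus B$ to $B$, so (4) gives $b(B)\le3k\lambda$. Then $|\delta(B)|\le4k\lambda$, contrary to Step 1.

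Therefore, for every port $P$, the set $P\cap A$ is non-empty and each of its components meets $A\cap B$. In the clique case, add to $P\cap A$ the branch sets rooted in $P$. The resulting sets are disjoint, connected, and pairwise adjacent, and they contain the respective sets $P\cap T$. They thus realize all virtual edges of $K$.

In the grid case, first replace $B\setminus A$ by the graph that Observation 7(2) provides for the complete graph on $A\cap B$. Then do the same with its clique model.

After treating all clusters, we have a graph $G_0^*$ with a $J$ minor. By Observation 7(2), an $R$-drawing of $G_0^*$ with at most $k^3|V(G_0)|=(hR)^{O(1)}$ crossings is a minor of $G_0$. Observation 7(1) completes the proof. ∎

### 4.4 Proof of Theorem 9

We use two density bounds.

**Proposition 18.**

1. (Kostochka, Thomason; see [10].) *A $K_m$-minor-free graph has average degree $O(m\sqrt{\log m})$.*
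2. (Norin and Postle [20].) *A $K_t$-minor-free bipartite graph with sides of sizes $n_1,n_2$ has at most $O(t\sqrt{n_1n_2\log t})+(t-2)(n_1+n_2)$ edges.*

Write $J=J_h$, and set $d=\lambda^{403}$ and $\sigma=\lambda^{410}$. Suppose that the conclusion of the theorem fails.

Obtain $G^+$ from $G$ by adding an independent set $I$ of $3t\lambda+1$ new vertices, each adjacent to exactly the vertices of $L$. Since $G^+\setminus L$ is $K_t$-minor-free, $G^+$ is $K_{4t}$-minor-free. We shall contradict this.

Let $F\subseteq G^+$ be an $R$-drawing of $J$ with the least number $n$ of crossings. Then $n\le2^{\lambda/2}$. A cross could replace its wall in the drawing, so:

$(\ast)$ *No crossing $W$ has a cross in $G^+$ that avoids $F\setminus W$.*

In each crossing fix $\sigma$ boxes of height $r+10$, called *sites*. They lie on the same horizontal paths, and are separated from one another and from the perimeter by at least $\lambda$ paths of the wall. This is possible if $c_2$ is large.

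**Step 1. Adding jumps.**

We grow a graph $F'$, initially $F$, by adding paths called *jumps*. A site is *touched* if it contains an end of a jump. A crossing is *saturated* if at least $d$ of its sites are touched.

We proceed in rounds, each starting with $Y=\emptyset$. Suppose that some untouched site $Z$ of an unsaturated crossing has an $F'$-path in $G^+$ from the inside of $Z$ to a vertex of $F'\setminus(Z\cup Y)$. Add this path to $F'$ as a jump *starting* in $Z$, and add its last vertex to $Y$. The round ends when there is no such path. Over all rounds, at most $d$ jumps start in any crossing, and they start in distinct sites.

We claim that each round at least halves the number of unsaturated crossings. There are then at most $\lambda/2+1$ rounds. During these rounds $F'$ has maximum degree at most $\lambda$, since a vertex is the last vertex of at most one jump per round.

Consider the first round for which the claim fails, and let $u$ crossings be unsaturated at its start. At its end, $|Y|\le du$, and the unsaturated crossings have at least $(\sigma-d)u/2$ untouched sites. For each such site $Z$, let $K_Z$ consist of the inside of $Z$ and all components of $G^+\setminus F'$ adjacent to it. Since the round has ended, the connected sets $K_Z$ are pairwise disjoint, and all outside neighbors of $K_Z$ lie in $D(Z)\cup Y$.

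By the degree bound, some vertex $v\in I$ is not in $F'$. Any $K_Z$ that meets $L\cup I$ must meet $L$, and hence contains $v$. Discard this one set, if it exists.

Contracting the remaining sets $K_Z$ gives a bipartite minor of $G$ whose other side is $Y\setminus I$. The first side is at least $\lambda^6$ times as large as the second. By Proposition 18(2), for some $Z$ the set $A$ of neighbors of $K_Z$ in $Y$ satisfies
$$|A|\le t+O(t\lambda^{-5/2})\le t+t/\log t.$$

Let $G_Z=G^+[K_Z\cup V(D(Z))]$. By $(\ast)$ and Lemma 3(1), $G_Z$ has no two disjoint paths with alternating ends among the pegs of $Z$. By Proposition 4, $Z$ is the wall of a flatness pair of $G_Z$. Lemma 6 gives a flatness pair of $G_Z$ of height $r$ whose compass lies in $K_Z$.

All neighbors of $K_Z$ outside $A$ belong to $G_Z$. So this is also a flatness pair of $G\setminus A$, and its compass avoids $L$. This contradiction proves the claim.

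From now on, $F'$ is the final graph, and every crossing is saturated.

**Step 2. Territories.**

Call the first edge of a jump its *link*. Without its links, $F'$ consists of $F$ with pendant trees attached. Partition $F$ into its crossings, its original vertices, and the remaining paths. Add to each part the trees attached to it, and call the resulting sets *territories*. At most four edges of $F$ leave any territory. By saturation, the territory of a crossing contains at least $d$ ends of links, counted with multiplicity.

Every link joins two different territories. Indeed, suppose that a link starts in a site $Z$ of $W$ and ends in the territory of $W$. It extends through a pendant tree to a $W$-path. This path ends at the last vertex of the same jump or of an earlier one. That vertex is outside $Z$, because $Z$ was untouched when the jump was added. Lemma 3(2) now contradicts $(\ast)$.

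Let $U$ be a union of territories. Its *terminals* are its original vertices and the ends in $U$ of the edges of $F$ leaving $U$.

**Claim A.** *There is a constant $C$ with the following property. Suppose that $U$ has at most $k$ terminals, where $1\le k\le\lambda^{107}$, and that $F'[U]$ has a model of $K_m$ with $m\ge Ck^3$. Then some set $B\subseteq U$ contains one of its branch sets, meets at most $k$ crossings, and contains $O(k^3)$ vertices of degree three in $F$. Moreover, $F'[B]$ has a $K_{m-k}$ minor.*

*Proof.* Apply Lemma 14 to $F'[U]$ and the terminals. Let $(B',B)$ be the resulting separation, and let $S=B'\cap B$. All neighbors in $F$ of vertices of $B\setminus S$ lie in $B$.

In any crossing, the horizontal and vertical paths avoiding $S$ form a connected graph. It contains all but at most $2k^2$ of the vertices of degree three in that wall. Call the crossing *inner* if this graph lies in $B\setminus S$. Every other crossing that meets $B$ also meets $S$, and it has $O(k^2)$ vertices of degree three in $B$. The original vertices in $B$ lie in $S$. So it suffices to show that there is no inner crossing.

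Suppose that there is one. In each inner crossing, walk clockwise along the perimeter from each corner until reaching $B$. Each side has $R-2>2k^2$ vertices of degree three, so these four paths are disjoint. Replace the wall by these paths, and join the ends of opposite paths by new paths of length two. Regard the new vertices as members of $B\setminus S$.

The result is a drawing $F^*$ of $J$ with fewer crossings, and it has $O(k^3)$ vertices of degree three in $B$. Shorten every run of more than three degree-two vertices in $B\setminus S$ to three vertices. Then $F^*$ is still a drawing, and it has $O(k^3)\le m-k$ vertices in $B$.

The clique model rooted at $S$ can replace these vertices. Hence $F^*$ is a minor of $G^+$. As it is subcubic, this contradicts the choice of $F$. ∎

**Claim B.** *Any two territories are joined by $O(\lambda)$ links.*

*Proof.* Let $m=\lceil 8^3C\rceil$. Suppose that $\lambda m^2$ links start in a crossing $W$ and end in one territory. A spanning tree of that territory has maximum degree at most $\lambda$. So it has disjoint subtrees $T_1,\dots,T_m$, each receiving at least $m$ of these links. For each subtree, label the starting sites of $m$ of its links by $1,\dots,m$.

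There are disjoint left-to-right paths $P_1,\dots,P_m$ in $W$ such that a site labeled $i$ meets $P_i$ only. The paths with smaller index pass above the site, and those with larger index pass below it. The $\lambda$ vertical paths between consecutive sites allow the necessary shifts.

Unite $P_i$, the sites labeled $i$, and $T_i$. These $m$ sets form a model of $K_m$ in two territories, which together have at most eight terminals. Every branch set has at least $R-2$ vertices of degree three in $F$. This contradicts Claim A. ∎

**Claim C.** *If a union $U$ of territories has at most $k=\lambda^{107}$ terminals, then $F'[U]$ has no clique minor of order $m=\lambda^{400}$.*

*Proof.* Otherwise take $B$ from Claim A. Without links, $F'[B]$ has cycle rank $O(k^3)$. It contains at most $kd$ links. So its cycle rank is $O(\lambda^{510})$. But its minor $K_{m-k}$ has cycle rank $\Omega(\lambda^{800})$. ∎

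**Step 3. Sets with small boundary.**

Define a weighted spanning subgraph $\Sigma$ of $F'$. It contains, with weight $1$, a spanning tree of each territory and all edges of $F$ between territories. It contains the links with weight $1/d$.

Now call a set $U$ *small* if it has at most $h/2$ original vertices. The edges of $J$ correspond to walks in $\Sigma$ that avoid the links and together use each edge at most twice. Hence
$$w(\delta(U))\ge\tfrac\gamma2|U\cap V(J)|\quad\text{for every small }U.\tag{5}$$
A *piece* is a small connected set $P$ of $\Sigma$ with $w(\delta(P))\le\lambda$.

**Claim D.** *Every non-empty small set $U$ with $b:=w(\delta(U))\le\lambda^{106}$ can be partitioned into $O(\lambda b)$ pieces.*

*Proof.* Let $\ell$ links have both ends in $U$, and put $y=b+\ell/d$. Then $U$ contains at most $2dy$ ends of links.

At most $b$ territories are split by $U$. Of the territories inside $U$, at most $2y$ belong to crossings and, by (5), $O(b)$ belong to original vertices. Every path territory inside $U$ is joined by an edge of $F$ to a territory of one of these two kinds. Either that territory meets $U$, or the edge lies in $\delta(U)$. So $U$ meets $O(y)$ territories, and their spanning trees induce on $U$ a forest $\Phi$ with $O(y)$ components.

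Let the *load* of $v\in U$ be the weight of its incident edges of $\Sigma$ that are not in $\Phi$. The total load is $O(y)$. Root $\Phi$, and repeatedly remove a lowest vertex whose remaining subtree has load greater than $1$. Then remove also all lowest common ancestors of removed vertices. In total, $O(y)$ vertices are removed.

Each remaining component has load at most $1$ and at most two outgoing edges of $\Phi$. These components, together with the removed vertices as singletons, partition $U$ into $O(\lambda y)$ pieces.

It remains to bound $y$. The union of the territories meeting $U$ has $O(b)\le\lambda^{107}$ terminals. By Claim C, contracting the pieces gives a graph with no clique minor of order $\lambda^{400}$. By Proposition 18(1) and Claim B,
$$\ell\le O(\lambda)\cdot O\big(\lambda^{400}\sqrt{\log\lambda}\big)\cdot O(\lambda y)\le dy/2.$$
Hence $y\le2b$. ∎

**Step 4. The clique minor.**

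Partition $V(\Sigma)$ into as few pieces as possible. The splitting procedure of Claim D, applied to all of $\Sigma$, shows that there are $O(\lambda(n+h))$ of them. Contract the pieces and divide all weights by $\lambda$. Call the result $H$, and set $\pi(P)=\gamma|P\cap V(J)|/(2\lambda)$.

We check the hypotheses of Lemma 17 with $\lambda^3$ in place of $\lambda$. Degrees in $H$ lie in $[1/\lambda,1]$. Together with the bound on $|V(H)|$ and (5), this gives (H1) and (H3).

For (H2), let $S\subseteq V(H)$ satisfy $w_H(\delta(S))\le\lambda^{105}$. We may assume that the union of $S$ is small. By Claim D and the minimality of the partition,
$$\mathrm{vol}(S)\le|S|\le O(\lambda^2)\,w_H(\delta(S))\le\lambda^3w_H(\delta(S)).$$

So $H$ contains as a minor every graph with at most $\gamma h/(2\lambda^{3c_0+1})$ vertices and edges. For large $c_2$, this includes $K_{4t}$. Since $H$ is a minor of $G^+$, we have the desired contradiction. ∎
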